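\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\cH{\mathcal{H}}
\def\cP{\mathcal{P}}
\def\dm{\delta_\mu}
\def\eps{\varepsilon}
\def\dist{\mathrm{dist}}
\def\Col{\mathrm{Col}_\mu}
\def\Esc{\mathrm{Esc}_\mu}

\begin{document}

\begin{center}\LARGE
The optimal density rate of collision and escape orbits\\
in the planar 3-body problem with crossing trajectories
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
We study two small bodies, of total mass $\mu$, that move in a plane around
the Sun on ellipses crossing each other. We prove that every such initial
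condition lies within $O(\dm)$ of one that leads to a collision, where
$\dm=\sqrt{\mu\log(1/\mu)}$. If a single encounter can eject one of the
bodies, the same holds with wandering points in place of collisions. The best
previous rate was $\mu^{1/(17+\eps)}$, for collisions in the circular
restricted problem \cite{GKZ}. In that problem we show that $\dm$ is optimal,
and we compute the limit, as $\mu\to0$, of the distance from the collision
orbits divided by $\dm$. The limit is zero if the ratio of the mean motions is
irrational. At a resonance, apart from exceptional cases, it is an explicit
positive number, which we obtain by extracting the crossing singularity from
the perturbing function.
\end{abstract}

\section{Introduction}

The initial conditions of the 3-body problem that lead to a collision have
measure zero \cite{saari}, but they could be abundant in the topological
sense. Alexeev \cite{alexeev} asked whether they are dense in some open subset
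of the phase space, a question that goes back to Siegel (see \cite{GKZ}).
Herman \cite{herman} asked the analogous question for wandering
points:\footnote{A point is wandering if it has a neighborhood that is
disjoint from its images under the flow for all large times. Herman's question
is whether these points are dense in each energy level.} are they dense? We
know of no answer to either question; for a recent mention of the first see
\cite{paradela}.

Both questions have a perturbative form. Let two of the bodies have total mass
$\mu\ll1$, and consider the domain where their ellipses cross. For $\mu=0$ the
collision orbits are dense there, and one can ask how large the gaps between
them become for $\mu>0$. Guardia, Kaloshin and Zhang \cite{GKZ} studied this
problem in the planar circular restricted case. They proved that the gaps are
$O(\mu^{1/20})$, and observed that the exponent can be raised to
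$1/(17+\eps)$. Their method is to cut off the singularity and to follow a KAM
torus of the modified system up to the planet. The punctured tori of
\cite{CL}, \cite{fejoz} and the second species solutions of \cite{BM} give
information of a different kind on collision and near-collision orbits. As far
as we know, the true size of the gaps has not been determined.

In this paper we show that it is
\[
\dm=\sqrt{\mu\log(1/\mu)}\ .
\]
First we prove that the collision orbits are $O(\dm)$-dense in every compact
subset of the crossing domain (Theorem~\ref{t:dense}). This holds for the full
planar problem, with any ratio of the two small masses, and for the circular
and elliptic restricted problems. The wandering points are also
$O(\dm)$-dense in the part of the domain where one encounter can eject a body.
Then we prove that, in the circular restricted problem, this rate cannot be
improved in any open set (Theorem~\ref{t:gap}). More precisely, let the
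asteroid make $p$ revolutions while the planet makes $q$, with $p,q$ coprime.
Apart from exceptional cases, the distance of the initial condition from the
collision orbits is
\[
\biggl(\frac{2a^{3/2}}{\sqrt{3\pi q|v|}}+o(1)\biggr)\dm\,,
\]
where $a$ is the semimajor axis of the asteroid and $v$ is the relative
velocity at the crossing points. For an irrational ratio of the mean motions
the distance is $o(\dm)$.

The starting point is the singularity extraction of Gronchi and Tardioli
\cite{GT}, which refines \cite{GM98}. The squared distance between the bodies
is replaced by its quadratic Taylor polynomial at a minimum point. The
resulting term is integrated explicitly, and the remainder is less singular by
one order. In \cite{GT} the integral is taken over both anomalies, and it
yields a jump in the secular vector field. Here we integrate along single
Keplerian orbits, and we find a logarithmic barrier, of height
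proportional to $\mu\log(1/s)$ at a distance $s$ from the collision. It is
well known that resonances can protect crossing orbits from encounters
\cite{pluto}, and singular resonant averages are studied in \cite{pansari},
\cite{MG}. We show that the barrier is effective down to
$s=\mu^{1/2+o(1)}$ and no further. This gives both the logarithm in $\dm$ and
the constant above.

The paper is organized as follows. In Sections~\ref{s:dom} and \ref{s:extr} we
describe the crossing domain and extract the singularity.
Section~\ref{s:last} deals with the last encounter before a collision or an
ejection, and in Section~\ref{s:dense} we prove the density estimate. In
Section~\ref{s:aver} we average the circular problem at a resonance, and in
Section~\ref{s:gap} we compute the size of the gaps.

\section{The crossing domain}
\label{s:dom}

Let the Sun have mass $1-\mu$ and the two small bodies have masses $\mu m_1$,
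$\mu m_2$, where $m_1\ge0$, $m_2>0$ are fixed and $m_1+m_2=1$. We identify the
plane with $\mathbb{C}$, and denote the scalar and cross products by $\cdot$
and $\wedge$. The heliocentric positions $X_1,X_2$ satisfy
\begin{equation}
\ddot X_j=-\frac{X_j}{|X_j|^3}-\mu m_{j'}\biggl[\frac{X_j-X_{j'}}{d^3}
+\frac{X_{j'}}{|X_{j'}|^3}-\frac{X_j}{|X_j|^3}\biggr],
\qquad\{j,j'\}=\{1,2\},
\label{motion}
\end{equation}
where $d=|\xi|$ and $\xi=X_1-X_2$. For $m_1=0$ this is the restricted problem.
It is called circular if, in addition, $X_2$ moves counterclockwise on the
unit circle.

We write a phase point as $z=(\cE,V)$. Here $\cE=(a_1,e_1,a_2,e_2)$ collects
the osculating semimajor axes and eccentricity vectors, and
$V=(\lambda_1,\lambda_2)$ the mean longitudes. Each orbit may be direct or
retrograde, and $\lambda_j$ is counted in the direction of motion. We set
$n_j=a_j^{-3/2}$ and $\nu=n_1/n_2$. Distances between phase points are
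measured with the maximum norm in these coordinates. On compact sets of
elements, the variation of constants formula gives
\begin{equation}
\dot\cE=O(\mu d^{-2})\,,\qquad\dot\lambda_j=n_j+O(\mu d^{-2})\ .
\label{gauss}
\end{equation}

On a conic with a focus at the origin, $1/|X|$ is a trigonometric polynomial
of degree one in the polar angle. Hence two different confocal conics that
meet have either one point of tangency or two transversal intersections. The
\emph{crossing domain} $\cC$ is the set of phase points with $d>0$ whose
ellipses intersect transversally. At a crossing point $X$ we denote by
$v_1,v_2$ the Keplerian velocities, so that $v_1\wedge v_2\ne0$, and we set
\[
v=v_1-v_2\,,\qquad\bar v=m_1v_1+m_2v_2\ .
\]
Let $\cC_{ej}$ be the open subset of $\cC$ where both crossing points satisfy
\begin{equation}
X\wedge\bar v\ne0\,,\qquad|\bar v|>m_1|v|\,,\qquad
|\bar v|+m_2|v|>\sqrt{2/|X|}\ .
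\label{eject}
\end{equation}
In the circular problem we have $|v|^2=3-1/a_1-2G$ at both points, with $G$
the angular momentum of the asteroid, and \eqref{eject} reduces to
$|v|>\sqrt2-1$.

We denote by $\Col$ the set of initial conditions for which the two small
bodies collide at a positive time. We denote by $\Esc$ the set of initial
conditions having a neighborhood in which the solutions exist for all $t>0$
and $|X_1(t)|\to\infty$ uniformly. The points of $\Esc$ are wandering.

In the following $\cK$ is a compact subset of $\cC$, and $\cE$ ranges in a
small neighborhood of the configurations occurring in $\cK$. The letters $C,c$
denote positive constants independent of $\mu$. We write $f\asymp g$ for
$cg\le f\le Cg$, and $o(1)$ refers to the limit $\mu\to0$.

\section{Extraction of the singularity}
\label{s:extr}

The function $V\mapsto d(\cE,V)$ vanishes at two points $V_1,V_2$ of the
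torus. They depend analytically on $\cE$ and have different values of
$\lambda_2$. We call \emph{passage} a lift $(\lambda_1^i,\lambda_2^i)\in\R^2$
of one of these points. Given a lift of $V$, the \emph{lead} and the
\emph{miss} of the passage $i$ are
\[
u_i=\lambda_2^i-\lambda_2\,,\qquad b_i=\lambda_1+\nu u_i-\lambda_1^i\ .
\]
Along a Keplerian motion the lead decreases and the miss is constant. The pair
$(u_i,b_i)$ is a system of affine coordinates centered at the passage.
Dropping the index, we have
\begin{equation}
\xi=\frac{b}{n_1}v_1-\frac{u}{n_2}v+O(u^2+b^2)\,,\qquad
\dot\xi=v+O(|u|+|b|)\ .
\label{linear}
\end{equation}
Following \cite{GT}, we introduce the approximated distance
\[
\hat d=\Bigl|\frac{b}{n_1}v_1-\frac{u}{n_2}v\Bigr|\,,
\]
whose square is the quadratic Taylor polynomial of $d^2$.

\begin{lemma}
We have
\begin{equation}
d\asymp\min_i\,(|u_i|+|b_i|)\ .
\label{equiv}
\end{equation}
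Moreover, in a punctured neighborhood of a passage,
\begin{equation}
\Bigl|\frac1d-\frac1{\hat d}\Bigr|\le C\,,\qquad
\Bigl|\frac{\partial}{\partial b}\Bigl(\frac1d-\frac1{\hat d}\Bigr)\Bigr|
\le\frac{C}{|u|+|b|}\ .
\label{remainder}
\end{equation}
\end{lemma}
\begin{proof}
Set $s=|u|+|b|$. Since $v_1\wedge v\ne0$, we have $d\asymp\hat d\asymp s$ for
small $s$, and \eqref{equiv} follows by compactness. The function
$\mathcal R=d^2-\hat d^2$ is $O(s^3)$ and $\partial_b\mathcal R=O(s^2)$. This
gives the first inequality in \eqref{remainder}. The second follows from
\[
\partial_b\Bigl(\frac1d-\frac1{\hat d}\Bigr)=
\frac12\Bigl(\frac1{\hat d^3}-\frac1{d^3}\Bigr)\partial_b\hat d^2
-\frac{\partial_b\mathcal R}{2d^3}\ .\qedhere
\]
\end{proof}

The estimates \eqref{remainder} are the planar counterpart of
\cite[Propositions 1, 2]{GT}. Now we integrate along a Keplerian orbit.

\begin{proposition}
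Fix a small $u_0>0$ and set $I(b)=\int_{-u_0}^{u_0}d^{-1}\,du$. As $b\to0$,
\[
I(b)=\frac{2n_2}{|v|}\log\frac1{|b|}+O(1)\,,\qquad
I'(b)=-\frac{2n_2}{|v|\,b}+O\Bigl(\log\frac1{|b|}\Bigr)\ .
\]
\label{p:log}
\end{proposition}
\begin{proof}
We can write $\hat d^2=n_2^{-2}|v|^2[(u-c_1b)^2+c_2^2b^2]$ with $c_2\ne0$.
Therefore
\[
\int_{-u_0}^{u_0}\frac{du}{\hat d}=\frac{n_2}{|v|}\sum_\pm
\mathrm{arsinh}\frac{u_0\pm c_1b}{|c_2b|}\,,
\]
which differs from $2n_2|v|^{-1}\log(1/|b|)$ by a function analytic at $b=0$.
We conclude by integrating \eqref{remainder} over $u$.
\end{proof}

\section{The last encounter}
\label{s:last}

By an \emph{arc} we mean a continuous family of phase points, or of solutions,
parametrized by a compact interval. Fix $\theta_0>0$, small in terms of $\cK$,
and let $r=r(\mu)$ satisfy $\sqrt\mu\le r\le C\dm$.

\begin{definition}
An arc of phase points is \emph{incoming at scale $r$} if $\cE$ stays within
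$o(1)$ of a configuration occurring in $\cK$ and there is a passage with the
following properties. On the whole arc $r/2\le u\le2r$ and $|b|\le\theta_0r$.
At one end $b\ge cr$, and at the other $b\le-cr$.
\end{definition}

\begin{lemma}
For small $\mu$, an incoming arc contains a point of $\Col$. If
$\cK\subset\cC_{ej}$, it also contains a point of $\Esc$.
\label{l:last}
\end{lemma}
\begin{proof}
Set $J=\xi\wedge\dot\xi$. By \eqref{linear}, on the arc we have
$|\xi|\asymp r$, $\xi\cdot\dot\xi<0$ and $J=b\,v_1\wedge v/n_1+O(r^2)$. Thus
$J$ has opposite signs at the two ends, where $|J|\ge cr$.

We follow each solution until $|\xi|$ returns to its initial value or a
collision occurs. By \eqref{motion}, the point $m_1X_1+m_2X_2$ has bounded
acceleration and
\[
\ddot\xi=-\mu\xi/|\xi|^3+F\,,\qquad|F|\le C|\xi|\ .
\]
The energy $h=|\dot\xi|^2/2-\mu/|\xi|$ is initially $|v|^2/2+o(1)$. As long as
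$|v|^2/4\le h\le|v|^2$, we have $|\xi\cdot\dot\xi|\le Cr$ and
\[
\frac{d}{dt}(\xi\cdot\dot\xi)=h+\frac{|\dot\xi|^2}2+O(r^2)
\ge c(1+|\dot\xi|^2)\ .
\]
Hence the duration and the length of the path of $\xi$ are $O(r)$. It follows
that $h$ changes by $O(r^2)$, so that the assumption on $h$ holds throughout.
Similarly, $J$ and the Laplace vector
$\mathcal A=-iJ\dot\xi-\mu\xi/|\xi|$ change by $O(r^3)=o(\mu)$.

Suppose that no collision occurs on the arc. Then each solution has a unique
time at which $\xi\cdot\dot\xi=0$, and this time depends continuously on the
solution. At this time $\xi,\dot\xi$ are nonzero and orthogonal, so that
$J\ne0$. This contradicts the change of sign of $J$ between the ends.

Now assume \eqref{eject}, and set $w=|v|\,\bar v/|\bar v|$. Since
$\bar v\wedge v\ne0$, there is a real $J_0\ne0$ such that
\[
\frac wv=\frac{J_0|v|+i}{J_0|v|-i}\ .
\]
Choose a point of the arc where $J=\mu J_0$. Its solution has no collision
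during the encounter, because $J$ does not vanish. We have
$\xi/|\xi|=\mp\dot\xi/|\dot\xi|+o(1)$ at the beginning and at the end of the
encounter respectively. Comparing the two values of $\mathcal A$, we find that
the final relative velocity is $w+o(1)$.

Therefore the bodies leave the crossing point $X$ with velocities
$\bar v+m_2w$ and $\bar v-m_1w$, up to $o(1)$. By \eqref{eject} these are
different positive multiples of the non-radial vector $\bar v$, and the first
gives a hyperbolic orbit. The second gives an elliptic orbit, since
$m_1|v_1|^2+m_2|v_2|^2<2/|X|$ and this sum has the same value for the new
velocities. The two conics are tangent at $X$ and so have no other common
point. Thus the two Keplerian motions are at a distance at least $ct$ at time
$t$ after the encounter. By a continuity argument, on any fixed time interval
the true solution satisfies $d\ge c(r+t)$ and is $o(1)$-close to these
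motions, because $\int\mu d^{-2}dt=O(\mu/r)$.

We take the interval so long that, at its end, $|X_1|$ is large and $\dot X_1$
is close to the asymptotic velocity of the hyperbola. Afterwards, as long as
$|X_1|\ge ct$, the second body moves in the field of a mass $1-\mu m_1$ up to
a force $O(\mu t^{-2})$, and
\[
\ddot X_1-\frac{\mu m_2}{1-\mu m_1}\ddot X_2=O(t^{-2})\ .
\]
Hence the elements of the second body and the velocity of the first remain
almost constant for all later times. The same is true for all nearby
solutions.
\end{proof}

\section{Density of the collision orbits}
\label{s:dense}

Let $z\in\cK$ have frequency ratio $\nu_z$, and let $\delta>0$ be small. By
Dirichlet's theorem there are coprime integers $p,q$ with
\begin{equation}
1\le q\le\delta^{-1/2}\,,\qquad|\nu_z-p/q|\le\delta^{1/2}/q\ .
\label{dirichlet}
\end{equation}
For $\nu$ near $\nu_z$ we define $z(\nu)$ by changing $a_1$ so that the
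frequency ratio is $\nu$, and by adding $S(\nu-\nu_z)$ to $\lambda_1$. Here
$S\ge2$ is a large constant depending only on $\cK$. We use
$\tau=\lambda_2-\lambda_2(0)$ as independent variable.

First we select a Keplerian collision orbit that keeps away from the earlier
passages. The selection is modeled on Ekeland's principle \cite{ekeland}.

\begin{lemma}
There exist $\nu_*$ with $|\nu_*-\nu_z|\le11\delta$, and
$T\in[c,C/(q\delta)]$, such that the Keplerian motion starting from $z(\nu_*)$
has a collision at $\tau=T$. Along this motion the distance $d_*(\tau)$
between the bodies satisfies
\begin{gather}
d_*(\tau)\ge c\,\varrho(\tau)\,,\qquad
\varrho(\tau)=\delta\bigl(1+\min(\tau,T-\tau)\bigr)\,,\qquad
0\le\tau\le T-\delta\,,
\label{clear}\\
\int_0^{T-\delta}\frac{d\tau}{d_*^2}\le
\frac C\delta\Bigl(1+\frac1q\log\frac1\delta\Bigr)\ .
\label{budget}
\end{gather}
\label{l:select}
\end{lemma}
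\begin{proof}
Let $\nu_0=\nu_z\pm10\delta$, with the sign chosen so as to move away from
$p/q$. Set $\eta=|\nu_0-p/q|$, so that
\[
10\delta\le\eta\le11\delta^{1/2}/q\,,
\]
and let $W=[\nu_0-2\delta,\nu_0+2\delta]$. Denote by $u_i(\nu)$, $b_i(\nu)$
the leads and misses at $z(\nu)$. The initial distance is bounded below, so
the passages with $u_i(\nu_0)<0$ satisfy $|\tau-u_i|+|b_i|\ge c$ for all
$\tau\ge0$. We disregard them. For the others we set $t_i=S+u_i(\nu_0)$. On
$W$ we have $b_i'=t_i+O(1)$, with $O(1)$ independent of $S$ and $i$. Thus, for
large $S$,
\begin{equation}
t_i/2\le b_i'\le2t_i\ .
\label{slope}
\end{equation}

We call \emph{chain} a class of passages modulo translations by $2\pi(p,q)$.
Along a chain, $t_i$ and $b_i(\nu)$ form arithmetic progressions with
differences $2\pi q$ and $2\pi q(\nu-p/q)$. Therefore
\[
b_i(\nu_0)=\pm(\eta t_i-B)\,,
\]
where $B$ depends only on the chain and the sign is that of $\nu_0-p/q$. For
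each of the two crossing points, the chains correspond bijectively to the
values of $B$ in a coset of $(2\pi/q)\Z$.

Set $A=4000$ and $t_{max}=2A/(q\eta)$. We say that a passage is \emph{active}
if $t_i\le t_{max}$ and $b_i$ has a zero $\nu_i\in W$. We need two facts.

(a) There is an active passage with $|\nu_i-\nu_0|\le\delta/2$. Indeed, take a
chain with $A\le qB\le A+2\pi$. Then $B/\eta\ge A\delta^{-1/2}/11$, which is
much larger than $q$ and $S$. So the chain has a member with
$|t_i-B/\eta|\le\pi q$, and $A/(2q\eta)\le t_i\le t_{max}$. By \eqref{slope},
\[
|\nu_i-\nu_0|\le\frac{2\pi q\eta}{t_i}\le\frac{4\pi q^2\eta^2}{A}
\le\frac\delta2\ .
\]

(b) For an active passage $|\eta t_i-B|\le4\delta t_i\le0.4\,\eta t_i$, so
that $0<B\le2.8A/q$. Hence the active passages belong to at most $N_0$ chains,
with $N_0$ an absolute constant. In each of these chains the values of
$\log t_i$ for the active passages differ by less than $1$.

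Let $\mathcal I$ be the union of the intervals $[\log t_i-1,\log t_i]$ over
the active passages, and let $f(t)$ be the measure of
$\mathcal I\cap(-\infty,\log t]$. By (b) we have $0\le f\le2N_0$. We choose an
active passage, denoted by the index $*$, that minimizes
\[
f(t_i)+4N_0|\nu_i-\nu_0|/\delta\ .
\]
By (a) we have $|\nu_*-\nu_0|\le\delta$. If $i$ is active and $t_i<t_*$,
minimality gives
\[
4N_0|\nu_i-\nu_*|/\delta\ge f(t_*)-f(t_i)\ge\min\bigl(1,\log(t_*/t_i)\bigr)\ .
\]
If $t_i<t_*$ and $i$ is not active, \eqref{slope} gives
$|b_i(\nu_*)|\ge\delta t_i/2$. In both cases
\begin{equation}
|b_i(\nu_*)|\ge c\,\delta\min(t_i,t_*-t_i)\ .
\label{margin}
\end{equation}

Set $T=u_*(\nu_*)$, so that $c\le T\le t_{max}$. Note that $\varrho\le C$ and
that two different leads differ by at least $c$. Hence, for $\tau\le T$, the
passages $i\ne*$ with $t_i\ge t_*$ satisfy $|\tau-u_i|+|b_i|\ge c$. For $i=*$
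we have $T-\tau\ge\varrho(\tau)/2$ if $\tau\le T-\delta$. Together with
\eqref{equiv} and \eqref{margin}, this proves \eqref{clear}.

By \eqref{equiv} the integral in \eqref{budget} is at most
\[
C\Bigl(T+\frac1\delta+\sum\frac1{|b_i(\nu_*)|}\Bigr)\,,
\]
where the sum runs over the passages with $t_i<t_*$ and $|b_i(\nu_*)|\le1$. In
a chain with $|B|\ge6A/q=3\eta t_{max}$, these passages satisfy
$|b_i(\nu_*)|\ge|B|/2$, and there are at most $1+t_{max}/q$ of them. Such
chains contribute at most
\[
C(q+t_{max})\log(2q)\le\frac{C}{q\delta}\log\frac1\delta\ .
\]
The number of the remaining chains is bounded. In each of them the misses form
a progression with difference at least $q\delta$ in absolute value, and they
satisfy $|b_i(\nu_*)|\ge c\delta$ by \eqref{margin}. So each contributes at
most $C/\delta+C\log(2+T)/(q\delta)$.
\end{proof}

Next we follow this Keplerian orbit with true solutions. As in \cite{GKZ} we
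use a cutoff, but ours is supported in a tube around the selected orbit.

\begin{proposition}
There are $\gamma,C>0$, depending only on $\cK$ and $m_1$, with the following
property. Assume that $\delta=O(\dm)$, that $\mu$ is small, and that
\begin{equation}
\mu\Bigl(1+\frac1q\log\frac1\delta\Bigr)\le\gamma\delta^2\ .
\label{small}
\end{equation}
Then $\dist(z,\Col)\le C\delta$. If $\cK\subset\cC_{ej}$, also
$\dist(z,\Esc)\le C\delta$.
\label{p:shadow}
\end{proposition}
\begin{proof}
Where $\mu d^{-2}$ is small, equations \eqref{gauss} take the form
\[
\frac{d\cE}{d\tau}=\mu P\,,\qquad\frac{d\lambda_1}{d\tau}=\nu(\cE)+\mu Q\,,
\qquad|P|+|Q|\le Cd^{-2}\ .
\]
Let $(\cE_*,\lambda_1^*(\tau))$ be the motion given by Lemma~\ref{l:select},
and set $y=\lambda_1-\lambda_1^*(\tau)$. We fix a small $\theta>0$, and then
$\gamma\ll\theta/S$. For $0\le\tau\le T-\delta$ we multiply $P,Q$ by a
Lipschitz cutoff, equal to $1$ for $|\cE-\cE_*|+|y|\le4\theta\varrho(\tau)$
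and to $0$ for $|\cE-\cE_*|+|y|\ge5\theta\varrho(\tau)$. By \eqref{clear}, on
its support we have $d\ge d_*/2$ and $\mu d^{-2}\le C\gamma$. By
\eqref{budget} and \eqref{small}, the modified perturbation has integral
$O(\gamma\delta)$ along any path.

Consider the solutions of the modified system that start from
$z(\nu_*+\sigma)$, with $|\sigma|\le2\theta\delta/S$. They satisfy
$y(0)=S\sigma$ and
\begin{gather}
|\cE(\tau)-\cE_*|\le C_0\theta\delta/S+O(\gamma\delta)\,,
\label{slow}\\
y(\tau')-y(\tau)=\bigl(\sigma+O(\gamma\delta)\bigr)(\tau'-\tau)
+O(\gamma\delta)\,,
\label{phase}
\end{gather}
with $C_0$ independent of $S$. Hence $y(T-\delta)\ge\theta\delta$ for the
largest value of $\sigma$, and $y(T-\delta)\le-\theta\delta$ for the smallest.
Choose a subarc on which $y(T-\delta)$ goes from $-\theta\delta$ to
$\theta\delta$ and stays between these values.

On this subarc we apply \eqref{phase} forward from $\tau=0$ and backward from
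$\tau=T-\delta$, and obtain $|y(\tau)|\le3\theta\varrho(\tau)$. For large $S$,
\eqref{slow} gives $|\cE-\cE_*|\le\theta\delta$. So the cutoff equals $1$
along these solutions, and they solve \eqref{motion}.

At $\tau=T-\delta$ the passage $*$ has lead $\delta+O(|\cE-\cE_*|)$ and miss
$y+O(|\cE-\cE_*|)$, with constants independent of $S$. By \eqref{slow} both
errors are at most $\theta\delta/2$ if $S$ is large. We have thus an incoming
arc at scale $\delta$, and Lemma~\ref{l:last} applies.
\end{proof}

We can now prove the first main result.

\begin{theorem}
Let $m_1\ge0$, $m_2>0$, and let $\cK\subset\cC$ be compact. There exist
$C,\mu_0>0$ such that
\[
\dist(z,\Col)\le C\sqrt{\mu\log(1/\mu)}\qquad
\mbox{for all }z\in\cK,\ 0<\mu<\mu_0\ .
\]
For each fixed $z\in\cK$ with irrational $\nu_z$ we have
$\dist(z,\Col)=o(\dm)$. If $\cK\subset\cC_{ej}$, both statements also hold for
$\Esc$. In all cases only $a_1$ and $\lambda_1$ need to be changed.
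\label{t:dense}
\end{theorem}
\begin{proof}
Condition \eqref{small} holds for every $q$ if $\delta=\gamma^{-1/2}\dm$ and
$\mu$ is small. If $\nu_z$ is irrational, then by \eqref{dirichlet} we have
$q\to\infty$ as $\delta\to0$. In this case \eqref{small} holds for small $\mu$
with $\delta$ any fixed positive multiple of $\dm$. We conclude by
Proposition~\ref{p:shadow}.
\end{proof}

\begin{remark}
About the elements of $z(\nu)$ we have used only that they are $C^1$ functions
of $\nu$, with derivatives bounded independently of $S$. If $m_1>0$ we can
also vary $a_2$ so as to keep the total energy fixed. In the circular problem
we can also vary $|e_1|$ so as to keep the Jacobi constant fixed. Thus, in
these two cases, the estimates hold within each level set of that integral.
\end{remark}

\section{Averaged equations at a resonance}
\label{s:aver}

From now on we consider the circular restricted problem. Let $L=\sqrt{a_1}$,
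let $\ell$ be the mean anomaly of the asteroid, and let $\varphi$ be the
longitude of the planet measured from the pericenter of the asteroid. The
variables $(L,G,\ell,-\varphi)$ are canonical, and the Hamiltonian is
\[
H=-\frac1{2L^2}-G-\mu R\,,\qquad R=\frac1d-X_1\cdot X_2-\frac1{|X_1|}\ .
\]
We fix $z\in\cC$, with coordinates $(L_0,G_0,\ell_0,\varphi_0)$, such that
$L_0^{-3}=p/q$ with $p,q$ coprime. We assume that the Keplerian motion through
$z$ has no collision. The constants may now depend on $z$. We set
\[
x=\ell-\frac pq\,\varphi\,,\qquad L=L_0+\dm Y\,,\qquad\Lambda=\log(1/\mu)\ .
\]

For $(L,G)=(L_0,G_0)$ the angle $x$ is constant along the Keplerian motions.
We call \emph{walls} the values of $x$ for which a collision occurs. Each
crossing point gives a coset of $(2\pi/q)\Z$ of walls. We set $k=1$ if the two
cosets are different, and $k=2$ if they coincide. Each wall $x_w$ corresponds
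to $k$ chains of passages, whose miss is $x-x_w$. Let $x_-<x_+$ be the
consecutive walls that enclose the value $x_0$ of $x$ at $z$.

Consider the resonant average
\[
U(x)=\frac1{2\pi q}\int_0^{2\pi q}
R\Bigl(L_0,G_0,x+\frac pq\varphi,\varphi\Bigr)\,d\varphi\,,
\]
which is analytic on $(x_-,x_+)$. A chain has one member in each period
$2\pi q$. Therefore Proposition~\ref{p:log} gives, as $x\to x_\pm$,
\begin{equation}
U=2\beta\log\frac1{|x-x_\pm|}+O(1)\,,\qquad
U'=-\frac{2\beta+o(1)}{x-x_\pm}\ .
\label{barrier}
\end{equation}
Here and below
\[
\alpha=\frac3{2L_0^4}\,,\qquad\beta=\frac k{2\pi q|v|}\ .
\]
Fix $\eps\in(0,1/10)$ and a large $Y_{max}$, and set
\[
\rho=\mu^{1/2-\eps}\,,\qquad\omega=\dm/\rho=\mu^\eps\sqrt\Lambda\,,\qquad
\Pi=[x_-+\rho,x_+-\rho]\times[-Y_{max},Y_{max}]\ .
\]
On a level set of $H$, let $\cP$ be the map that takes the values of $(x,Y)$
at $\varphi=\varphi_0$ to those at $\varphi=\varphi_0+2\pi q$. The next proof
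is the averaging procedure of \cite{neishtadt}, carried out to a finite order
and with an integral norm in the fast angle.

\begin{proposition}
Let $N>0$, and consider the levels of $H$ within $O(\dm)$ of $H(z)$. For small
$\mu$ the map $\cP$ is defined near $\Pi$ and preserves area, and the
corresponding pieces of solutions satisfy $d\ge c\rho$. There is a real
analytic function
\begin{equation}
\cH(x,Y)=\alpha Y^2+U(x)/\Lambda+O(\omega)
\label{normal}
\end{equation}
such that $\cP$ differs by $O(\mu^N)$ from the flow of
$\dot x=\partial_Y\cH$, $\dot Y=-\partial_x\cH$ at time $-2\pi q\dm$. Both
estimates hold, uniformly in the level, in a complex neighborhood of $\Pi$ of
width $c\rho$ in $x$ and $c$ in $Y$.
\label{p:normal}
\end{proposition}
\begin{proof}
Let $D(\varphi)$ be the sum of $\rho$ and the distance of $\varphi$ from the
values at which a lead vanishes, for the elements of $z$. By \eqref{equiv}, for
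these elements $d\ge cD$ when $x\in[x_-+\rho,x_+-\rho]$. A complex
displacement of $x$ by a small multiple of $\rho$, and of $L,G$ by
$O(\dm)=o(\rho)$, preserves the inequality $\mathrm{Re}\,d^2\ge cD^2$. In this
complex domain $R=O(D^{-1})$ and $\partial_{L,G}R=O(D^{-2})$.

Since $\mu/\rho^2\to0$ and $\mu/\rho=o(\dm)$, we can solve the equation
$H=\mathrm{const}$ for $G=G_0+O(\dm)$ by contraction. With $\varphi$ as time,
the conjugate variables $(x,L)$ have the $2\pi q$-periodic Hamiltonian
$G-pL/q$. Up to a constant, this is
\[
K=-\alpha\dm^2Y^2-\mu R\Bigl(L_0,G_0,x+\frac pq\varphi,\varphi\Bigr)
+O(\dm^3+\mu\dm D^{-2})\ .
\]
Over a period, $\int D^{-1}d\varphi=O(\Lambda)$ and
$\int D^{-2}d\varphi=O(1/\rho)$. Hence the mean of $-K/\dm^2$ has the form
\eqref{normal}. In the variables $(x/\rho,Y)$ the Hamiltonian is
$F=K/(\rho\dm)$, and
\[
\|F\|:=\int_0^{2\pi q}\sup|F(\cdot,\varphi)|\,d\varphi=O(\omega)\,,
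\]
where the supremum is taken over a complex neighborhood of fixed width. By
Cauchy's estimates, during a period these variables move by $O(\omega)$. This
proves the first assertion.

Suppose that $F=F_0+f$, with $F_0$ autonomous, $\|F_0\|=O(\omega)$ and
$\|f\|=O(\omega^j)$. At the start $F_0=0$ and $j=1$. Let $\bar f$ be the mean
of $f$, and let $\chi=\int_{\varphi_0}^\varphi(f-\bar f)$. Then $\chi$ is
periodic and $\sup|\chi|\le2\|f\|$. The Lie transform generated by $\chi$
replaces $F$ by $F_0+\bar f+f_1$. The remainder $f_1$ consists of integrals,
along the flow of $\chi$, of the Poisson brackets of $\chi$ with $F$ and with
$f-\bar f$. By Cauchy's estimates $\|f_1\|=O(\omega^{j+1})$ in a neighborhood
that is narrower by a fixed amount. The transformation is the identity at
$\varphi=\varphi_0$, so it does not change $\cP$.

After finitely many steps $\|f\|=O(\mu^N)$, and $F_0$ differs from the mean of
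the initial $F$ by $O(\omega^2)$. We take $\cH=-F_0/\omega$, and compare the
flows of $F_0$ and $F_0+f$ by Gronwall's inequality.
\end{proof}

\section{The size of the gaps}
\label{s:gap}

By \eqref{barrier}, at a distance $\mu^\sigma$ from a wall we have
$U/\Lambda=2\beta\sigma+o(1)$. We show that the threshold between confinement
and collision is $\cH=\beta$, which corresponds to $\sigma=1/2$.

We use Moser's twist theorem \cite{moser} in the following form. Consider the
map $(\vartheta,I)\mapsto(\vartheta+\vartheta_0+I,I)$ of the annulus
$|I|\le1$, with $\vartheta_0\in[0,2\pi]$. There is an integer $l$ such that
every map sufficiently close to it in the $C^l$ norm, uniformly in
$\vartheta_0$, has an invariant curve going around the annulus, provided that
every closed curve going around the annulus meets its image.

\begin{proposition}
Let $\kappa'<2L_0\sqrt{\beta/\alpha}$. For small $\mu$, all the solutions that
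start within $\kappa'\dm$ of $z$ exist for $t\in\R$, and remain in a compact
subset of the phase space.
\label{p:trap}
\end{proposition}
\begin{proof}
Set $E_1=\beta(1-3\eps)$ and $E_2=\beta(1-5\eps/2)$. The given solutions reach
$\varphi=\varphi_0$ with $x=x_0+o(1)$ and $|Y|\le\kappa'/(2L_0)+o(1)$. If
$\eps$ is small, they therefore satisfy $\cH<E_1$ there. We construct an
invariant curve between the levels $E_1$ and $E_2$.

\emph{The level curves.} Let $s$ be the distance of $x$ from the walls and
$\rho_1=\mu^{1/2-7\eps/4}$. For $\rho\le s\le\rho_1$, by \eqref{barrier},
\eqref{normal} and Cauchy's estimates, $\cH$ increases towards the nearer wall
and
\[
|\partial_x\cH|\ge\frac\beta{\Lambda\rho_1}-\frac{C\omega}\rho
\ge\frac c{\Lambda\rho_1}\longrightarrow\infty\ .
\]
For $s\ge\rho_1$ we have $U/\Lambda\le\beta(1-7\eps/2)+o(1)$, so that
$|\partial_Y\cH|\ge c$ wherever $\cH\ge E_1$. Moreover $\cH$ is strictly
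convex in $Y$, and $\cH>E_2$ on $\partial\Pi$. It follows that, for
$E\in[E_1,E_2]$, the set $\{\cH\le E\}$ is a disc whose boundary is a periodic
orbit of $\cH$, and $|\nabla\cH|\ge c$ on this orbit.

The time spent by the orbit in the region $s\le\rho_1$ is $o(1)$, because
there $Y$ varies monotonically with diverging speed. In the other region
$|\dot x|\ge c$, and $|\dot x|\to2\sqrt{\alpha E}$ for each fixed $x$. Hence
the period is
\[
T(E)=\frac{x_+-x_-}{\sqrt{\alpha E}}+o(1)\ .
\]
By the mean value theorem, there is $E_0$ in the middle third of $[E_1,E_2]$
with $|T'(E_0)|\ge c$.

\emph{The angle variable.} We call a function \emph{tame} if each of its
derivatives is bounded by a negative power of $\mu$, with exponents
independent of $N$. By Cauchy's estimates $\cH$ is tame. On the annulus
$E_1\le\cH\le E_2$, so are its Hamiltonian vector field $\mathsf X$ and the
field $\mathsf Z=\nabla\cH/|\nabla\cH|^2$. Since $\mathsf X\cH=0$ and
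$\mathsf Z\cH=1$, we have $[\mathsf X,\mathsf Z]=\psi\mathsf X$ with $\psi$
tame.

Let $\mathsf t$ be the time along $\mathsf X$, counted from an integral curve
of $\mathsf Z$, for up to two turns. Then
$\mathsf X\mathsf Z\mathsf t=\psi$. By induction,
$\mathsf X\mathsf Z^j\mathsf t$ is a polynomial in
$\psi,\mathsf Z\psi,\mathsf Z^2\psi,\dots$, and $\mathsf Z^j\mathsf t$
vanishes on the initial curve for $j\ge1$. Integrating along the level curves,
over a bounded time, we find that $\mathsf t$ is tame, and hence so is $T$.
The map $(\mathsf t,\cH)$ has Jacobian $\pm1$. Therefore the coordinates
$\vartheta=2\pi\mathsf t/T(\cH)$, $E=\cH$ are tame, together with their
inverse.

\emph{The invariant curve.} Set $\Omega=-4\pi^2q/T$, so that
$|\Omega'(E_0)|\ge c$. For a large $M$, independent of $N$, the function
$I=\mu^{-M}(\Omega(E)-\Omega(E_0))$ is a tame coordinate near $E_0$ on the
range $|I|\le2$. By Proposition~\ref{p:normal}, the map $\cP$ is
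$O(\mu^{N'})$-close in the $C^l$ norm to
\[
\mathcal T(\vartheta,I)=\bigl(\vartheta+\dm\Omega(E_0)+\dm\mu^MI,\ I\bigr)\,,
\]
where $N'\to\infty$ as $N\to\infty$.

Let $n$ be the integer part of $\mu^{-M}/\dm$. The affine maps
$\mathcal T^{\pm j}$, $j\le n$, have uniformly bounded derivatives. Hence
$\mathcal T^{-n}\cP^n$ is a composition of $n$ maps
$\mathcal T^{-j-1}\cP\,\mathcal T^j$, each $O(\mu^{N'})$-close to the
identity. For large $N$, it follows that $\cP^n$ is $o(1)$-close in $C^l$ to
$(\vartheta,I)\mapsto(\vartheta+\vartheta_0+I,I)$, for some
$\vartheta_0\in[0,2\pi]$.

In $n$ iterations $\cH$ changes by $o(1)$. So $\cP^n$ is defined on the discs
bounded by the curves that go around this annulus. It preserves their areas,
and thus each of these curves meets its image. Moser's theorem gives a
$\cP^n$-invariant curve. The disc that it bounds is $\cP^n$-invariant and
contains $\{\cH\le E_1\}$, and the intermediate iterates of the disc lie in
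$\Pi$. The given solutions therefore satisfy $d\ge c\rho$ and
$(L,G)=(L_0,G_0)+O(\dm)$ for all times.
\end{proof}

\begin{proposition}
Assume $k=1$, and let $Y_2>Y_1>\sqrt{\beta/\alpha}$. Consider the points
obtained from $z$ by replacing $a_1$ with $(L_0+\dm Y)^2$, for
$Y\in[Y_1,Y_2]$. For small $\mu$ one of them belongs to $\Col$. If
$z\in\cC_{ej}$, one of them belongs to $\Esc$.
\label{p:through}
\end{proposition}
\begin{proof}
Set $r=\sqrt\mu\,\Lambda^{1/4}$, so that $\mu/r=o(r)$ and $r=o(\dm)$. We number
by $j=0,1,\dots$ the passages of the chain of $x_-$ whose initial lead is
larger than $1$. Let $b_j$ be the miss of the $j$-th passage at the moment
when its lead equals $r$. We follow each solution as long as the preceding
misses are larger than $\theta_0r$.

Consider a passage with miss $b$, followed to its end if $b>\theta_0r$, and
until the lead is $r$ otherwise. By \eqref{gauss}, \eqref{equiv} and a
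continuity argument, it perturbs the elements and the longitudes by
$O(\mu/(r+|b|))=o(\dm)$. While $x$ moves from $x_0$ towards $x_-$, the other
chains have misses bounded away from zero, because $k=1$. They contribute
$O(\mu)$ in each period. Since $\nu-p/q=-2\alpha\dm Y+O(\dm^2)$, we obtain
\begin{equation}
b_{j+1}-b_j=-4\pi q\alpha\,\dm\,\bigl(Y+o(1)\bigr)\,,
\label{step}
\end{equation}
where $Y$ denotes the current value. Moreover $b_j=x-x_-+O(\dm)$ during the
$j$-th period.

We claim that $Y$ stays bounded and larger than $c_0$, where
$4\alpha c_0^2=\alpha Y_1^2-\beta$ and $c_0>0$. As long as this is true, at
most $O(1/\dm)$ periods elapse. While the iterates of $\cP$ remain in $\Pi$,
the function $\cH$ is then constant up to $o(1)$. Since
$U/\Lambda\le\beta+o(1)$ in $\Pi$, and $Y$ changes by $o(1)$ in a period, we
have $2c_0-o(1)\le Y\le Y_2+o(1)$ until $x-x_-\le2\rho$. By \eqref{step}, the
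remaining passages change $L$ by at most
\[
C\sum_j\frac\mu{r+|b_j|}\le C\frac\mu r+C\frac\mu{\dm}\log\frac\rho{\dm}
\le\bigl(C\eps+o(1)\bigr)\dm\,,
\]
where $C$ depends on $c_0$ but not on $\eps$. Choosing $\eps$ small, we obtain
the claim.

On compact subsets of $(x_-,x_+)$, the conservation of $\cH$ also shows that
$Y$ differs by $o(1)$ from its initial value $Y_{in}$. Hence the first index
with $b_j\le\theta_0r$ is
\[
j=\frac{x_0-x_-+o(1)}{4\pi q\alpha\,\dm\,Y_{in}}\ .
\]
Let $n$ be an integer strictly between the values of this index for
$Y_{in}=Y_2$ and $Y_{in}=Y_1$. We call $Y_{in}$ \emph{good} if
$b_0,\dots,b_{n-1}>\theta_0r$ and $b_n>-\theta_0r$. This is an open condition.
The value $Y_1$ is good, with $b_n>\theta_0r$, and $Y_2$ is not good.

For every good value, \eqref{step} gives $b_j\ge c\dm$ for all $j<n$, and
$c\dm$ is much larger than $r$. By continuity, the same inequalities hold at
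the smallest value that is not good, so that $b_n=-\theta_0r$ there. Thus on a
subarc $b_n$ goes from $\theta_0r$ to $-\theta_0r$ and stays between these
values. This gives an incoming arc at scale $r$, and Lemma~\ref{l:last}
applies.
\end{proof}

We collect these results in the second main theorem.

\begin{theorem}
Consider the planar circular restricted problem. Let $z\in\cC$ have semimajor
axis $a$, angular momentum $G$, and mean motion $a^{-3/2}=p/q$ with $p,q$
coprime. Assume that the Keplerian motion through $z$ has no collision, and
set
\[
\kappa=\frac{2a^{3/2}}{\sqrt{3\pi q|v|}}\,,\qquad|v|=\sqrt{3-1/a-2G}\ .
\]
If no Keplerian motion with the same $a,G$ has collisions at both crossing
points, then
\[
\lim_{\mu\to0}\frac{\dist(z,\Col)}{\sqrt{\mu\log(1/\mu)}}=\kappa\ .
\]
Otherwise the lower limit is at least $\sqrt2\,\kappa$. Consequently, for each
compact set $\cK\subset\cC$ with nonempty interior and for small $\mu$,
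\[
c\sqrt{\mu\log(1/\mu)}\le\sup_{z\in\cK}\dist(z,\Col)\le
C\sqrt{\mu\log(1/\mu)}\ .
\]
In the domain $|v|>\sqrt2-1$, all these statements also hold for $\Esc$ and
for the set of wandering points.
\label{t:gap}
\end{theorem}
\begin{proof}
The two cases correspond to $k=1$ and $k=2$, and
$2L_0\sqrt{\beta/\alpha}=\sqrt k\,\kappa$. Proposition~\ref{p:trap} gives the
lower bounds for $\Col$ and $\Esc$. The union of the orbits that start in the
open ball of radius $\kappa'\dm$ around $z$ is open, invariant and of finite
volume. By Poincar\'e's recurrence theorem it contains no wandering point.

For $k=1$, Proposition~\ref{p:through} gives the matching upper bound, since
$Y_2$ can be taken arbitrarily close to $\sqrt{\beta/\alpha}$. Finally, every
open subset of $\cC$ contains a resonant point that is not on a wall, and the
uniform upper bound is Theorem~\ref{t:dense}.
\end{proof}

\section{Conclusions and future work}

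We have determined the rate at which collision orbits become dense in the
crossing domain of the planar circular restricted problem, replacing the
exponent $1/(17+\eps)$ of \cite{GKZ} with the optimal rate
$\sqrt{\mu\log(1/\mu)}$. The gaps of this size lie at the mean motion
resonances, and their width is determined by the coefficient of the singular
term of the perturbing function. The wandering points become dense at the same
rate wherever one encounter can eject the asteroid.

The upper bounds also hold for the elliptic restricted problem and for the
full planar problem. We have not proved that they are optimal there, since
with more than two degrees of freedom the invariant tori do not confine the
motion. In the circular problem, we have obtained only a lower bound for the
constant at the resonant tori that carry an orbit through both crossing
points. The original questions of Alexeev and Herman, which concern exact
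density for fixed masses, are not decided by these results.

\end{document}
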